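# Boundary determination and scattering rigidity of projective structures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask whether the directions in which geodesics enter and leave a manifold determine an affine connection, up to a diffeomorphism and a projective change. No metric or travel time is given. In every dimension, we recover the jet of the connection at a strictly convex boundary point and prove that simple analytic connections are rigid. On surfaces, we prove that all simple smooth connections are rigid. This extends the Pestov–Uhlmann theorem to non-Hamiltonian geodesic flows, including Gaussian thermostats.

## 1. Introduction

Let $M$ be a compact manifold of dimension $n\ge2$ with boundary, carrying a torsion-free affine connection $\nabla$. Regard the geodesics as oriented curves without a parameter, and record where and in which direction each of them enters and leaves $M$. This is the scattering relation $\mathcal S$ of Definition 2.1. It depends only on the projective class of $\nabla$, and we ask whether it determines that class up to a diffeomorphism. For simple connections, we answer affirmatively in the smooth category when $n=2$, and in the analytic category for all $n$. The smooth case with $n\ge3$ is not settled here.

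Two features separate this problem from the Riemannian one. The gauge contains an arbitrary one-form besides the diffeomorphism. Also, the geodesics need not extremize any functional, so there is no boundary distance function, symplectic form or Liouville measure to work with.

One motivation comes from Gaussian thermostats, the dissipative flows of nonequilibrium statistical mechanics. Their trajectories are the geodesics of Weyl connections [22]. More generally, for $n=2$ our curves are the solutions of $y''=A_0+A_1y'+A_2y'^2+A_3y'^3$, with four unknown coefficients $A_j(x,y)$.

For Riemannian metrics, the jet at a convex boundary was recovered in [11]. Analytic rigidity was proved in [21], and with a magnetic field in [10]. Pestov and Uhlmann [17] proved rigidity of simple smooth surfaces, and [6] extended this to magnetic systems. For $n\ge3$, smooth rigidity holds under a convex foliation condition [20]. Stefanov [19] recovered the jet of a Lorentzian metric from light rays, up to a diffeomorphism and a conformal factor. See [23] for global analytic Lorentzian results and [8] for general Hamiltonians.

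All those flows are Hamiltonian, and much less is known without that structure. On surfaces, the linear ray transform is injective, up to exact forms, on functions and one-forms for general families of curves [1]. For thermostats, tensor tomography is known under curvature-type conditions [2]. For negatively curved thermostats on closed surfaces, a smooth orbit equivalence isotopic to the identity determines the conformal class [7]. LeBrun and Mason [12] showed that Zoll projective structures on $\mathbb{RP}^2$ are standard. To our knowledge, neither boundary determination nor scattering rigidity was known for general connections, or for simple thermostats.

**Brief description of the approach.** For the jet and the analytic results we use the scheme of [19]. There, the diffeomorphism and the conformal factor are fixed together by a Cauchy problem. Short rays then force the first nonzero Taylor coefficient of the difference of two metrics to be pure gauge, which the normalization excludes. Here the projective one-form takes the place of the conformal factor. The maximizing property used in [19] is unavailable, and we replace it by a parabolic rescaling.

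Knowing the jet, we can extend two connections with the same data by a common exterior. On a surface, this lets us transfer smooth first integrals from one flow to the other. As in [17], and in the twistor language of [3, 4], the transfer preserves holomorphicity in the fibers. For each point $p$, we construct a holomorphic first integral vanishing exactly on the geodesics through $p$. A count of zeros, modeled on the holomorphic discs of [12], shows that the corresponding geodesics of the second connection also pass through one point.

The construction needs holomorphic integrating factors [18]. Their usual existence proof relies on the Liouville measure. We start instead from one explicit first integral with a positivity property (Lemma 6.1), and combine it with the large curvature argument of [15].

## 2. Main results

Let $SM$ be the bundle of rays in $TM$. Greek indices run from $1$ to $n-1$, Latin ones from $1$ to $n$, and boundary coordinates $x=(x',x^n)$ have $x^n\ge0$ in $M$.

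**Definition 2.1.** Let $(x,v)\in SM$ be based on $\partial M$ and point strictly inward. If the geodesic issued from it returns to $\partial M$, for the first time at $y$ and in the direction $w$, we set $\mathcal S(x,v)=(y,w)$.

For a one-form $\upsilon$, the connection
$$\nabla^\upsilon_XY=\nabla_XY+\upsilon(X)Y+\upsilon(Y)X$$
has the same unparameterized geodesics as $\nabla$.

**Definition 2.2.** We call $\nabla$ and $\hat\nabla$ *gauge equivalent* if $\nabla=(\psi^*\hat\nabla)^\upsilon$ for a one-form $\upsilon$ and a diffeomorphism $\psi$ with $\psi=\mathrm{Id}$ and $d\psi=\mathrm{Id}$ at the points of $\partial M$.

Gauge equivalent connections have the same $\mathcal S$. If two scattering relations agree only after conjugation by a diffeomorphism fixing $\partial M$ pointwise, one first pulls back by that diffeomorphism.

**Definition 2.3.** The boundary is *strictly convex* at $x_0$ in the direction $\xi\in T_{x_0}\partial M$ if
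$$\mathrm{II}(\xi,\xi):=\Gamma^n_{\alpha\beta}(x_0)\xi^\alpha\xi^\beta>0.$$
The connection is *simple* if $\partial M$ is strictly convex at all points and in all directions, and $(x,w)\mapsto(x,\exp_xw)$ is a diffeomorphism onto $M\times M$ from the set of vectors whose geodesic segments lie in $M$.

Both notions are gauge invariant.

**Theorem 2.1 (Boundary recovery).** Let $\partial M$ be strictly convex at $x_0$ in the direction $\xi_0$ for two smooth connections $\nabla$, $\hat\nabla$. Assume that $\hat{\mathcal S}=\mathcal S$ on the inward rays near $(x_0,\xi_0)$. Then there are $\psi$ and $\upsilon$ as in Definition 2.2, defined near $x_0$, such that $(\psi^*\hat\nabla)^\upsilon-\nabla$ vanishes to infinite order on $\partial M$ near $x_0$. If the assumptions hold at every $x_0\in\partial M$, then $\psi$ and $\upsilon$ can be taken global.

Analytic means real analytic up to the boundary.

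**Theorem 2.2 (Rigidity for analytic connections).** Let $M$, $\partial M$, $\nabla$ and $\hat\nabla$ be analytic.

(a) Under the assumptions of Theorem 2.1, $\nabla=(\psi^*\hat\nabla)^\upsilon$ near $x_0$, with $\psi$ and $\upsilon$ analytic.

(b) If both connections are simple and $\hat{\mathcal S}=\mathcal S$, then they are gauge equivalent on $M$.

**Theorem 2.3 (Rigidity for simple surfaces).** Two simple smooth connections on a compact surface with $\hat{\mathcal S}=\mathcal S$ are gauge equivalent.

A Gaussian thermostat consists of a Riemannian metric $g$ and a one-form $\omega$. Its trajectories are the geodesics of the Weyl connection
$$\nabla_XY=\nabla^g_XY+\omega(X)Y+\omega(Y)X-g(X,Y)\omega^\sharp.\tag{2.1}$$
This connection is unchanged by $(g,\omega)\mapsto(e^{2\varphi}g,\omega-d\varphi)$.

**Corollary 2.4.** Let $(g,\omega)$ and $(\hat g,\hat\omega)$ be simple thermostats on a compact surface, with $\hat g$ conformal to $g$ at the points of $\partial M$. If $\hat{\mathcal S}=\mathcal S$, then
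$$\psi^*\hat g=e^{2\varphi}g,\qquad\psi^*\hat\omega=\omega-d\varphi$$
for some $\varphi\in C^\infty(M)$ and some diffeomorphism $\psi$ fixing $\partial M$ pointwise.

The case $\omega=\hat\omega=0$ is the scattering rigidity of simple surfaces [17].

## 3. Preliminary results

### 3.1. Tensors preserving directions

**Lemma 3.1.** Let $B:\mathbb R^d\to\mathbb R^d$ be a homogeneous polynomial map of degree one or two. If $B(\xi)$ is parallel to $\xi$ on a nonempty open set, then $B(\xi)=c(\xi)\xi$ with a polynomial $c$.

*Proof.* This is clear for $d=1$. For $d\ge2$, the polynomial identities $B^i\xi^j=B^j\xi^i$ hold everywhere. Thus $\xi^i$ divides $B^i$, and the quotient does not depend on $i$. ∎

In particular, we get Weyl's classical theorem: connections with the same unparameterized geodesics differ by a change $\nabla\mapsto\nabla^\upsilon$.

### 3.2. Boundary normal coordinates

**Lemma 3.2.** Fix an inward transversal vector field $\nu$ along $\partial M$. There is a vector field $T$ near $\partial M$, equal to $\nu$ on $\partial M$, with the following property. Extend local coordinates $x'$ on $\partial M$ to be constant along $T$, and let $x^n$ be the flow parameter of $T$. Then, for some $\upsilon$, the Christoffel symbols of $\nabla^\upsilon$ satisfy
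$$\Gamma^i_{nn}=0,\qquad\Gamma^\alpha_{\alpha n}=0,\qquad\Gamma^\alpha_{\alpha\beta}=0.\tag{3.1}$$
If the data are analytic, so are $T$ and $\upsilon$.

*Proof.* Let $T_0$ be the velocity field of the affinely parameterized geodesics issued from $\nu$. We seek $T=\phi T_0$. Then
$$\nabla^\upsilon_TT=\big(T_0\phi+2\upsilon(T)\big)T,\qquad\operatorname{tr}\nabla^\upsilon T=\phi\operatorname{tr}\nabla T_0+T_0\phi+(n+1)\upsilon(T).$$
Both vanish if $\upsilon(T)=-\frac12T_0\phi$ and $\phi$ solves the non-characteristic Cauchy problem
$$(n-1)T_0\phi=2\phi\operatorname{tr}\nabla T_0,\qquad\phi|_{\partial M}=1.$$
This is a linear ODE along $T_0$, with a positive solution. We obtain the first two equations in (3.1).

Adding to $\upsilon$ a form $\upsilon_\beta\,dx^\beta$ preserves those two equations and adds $n\upsilon_\beta$ to $\Gamma^\alpha_{\alpha\beta}$. This gives the third. ∎

### 3.3. Simple connections

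The following facts hold as in the Riemannian case [16, Chapter 3]. They rest on compactness, strict convexity and the inverse function theorem.

For a simple connection, distinct unoriented geodesics meet at most once. The forward and backward exit times are continuous on $SM$. The entry ray of the geodesic through $(x,v)$ depends smoothly on $(x,v)$ for interior $x$.

Extend $\nabla$ smoothly past $\partial M$. The nearby level sets of a boundary defining function are strictly convex, and they bound slightly larger simple manifolds $M'\supset M$. A geodesic leaving $M$ reaches $\partial M'$ transversally without returning to $M$.

### 3.4. Matched points

Let $\nabla$ and $\hat\nabla$ be simple, with $\hat{\mathcal S}=\mathcal S$. For a $\nabla$-geodesic $\gamma$, let $\hat\gamma$ be the $\hat\nabla$-geodesic with the same entry and exit rays. Write $\gamma_{p,v}$ for the $\nabla$-geodesic through $(p,v)$.

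We call an interior point $p$ *matched* if all the curves $\hat\gamma_{p,v}$ have a common point $\psi(p)$. That point is unique. It is also interior, since otherwise two different geodesics through $p$ would share an endpoint. By compactness and uniqueness, the matched points form a closed subset of the interior, on which $\psi$ is continuous.

Let $p_0$ be matched, and fix independent directions $v_1,v_2$ in a chart at $p_0$. The curves $\hat\gamma_{p_0,v_j}$ cross at $\psi(p_0)$ with independent tangents. In a chart there, project linearly to a plane so that the tangents stay independent. By the implicit function theorem, the projected arcs of $\hat\gamma_{p,v_1}$ and $\hat\gamma_{p,v_2}$ cross exactly once for $p$ near $p_0$. Let $y(p)\in\hat\gamma_{p,v_1}$ be the point above the crossing. Then
$$y\text{ is smooth near }p_0,\text{ and }y(p)=\psi(p)\text{ for matched }p\text{ near }p_0.\tag{3.2}$$
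For analytic data, $y$ is analytic.

**Lemma 3.3.** Assume in addition that $\hat\nabla-\nabla$ vanishes to infinite order on $\partial M$. If every interior point is matched, and the same holds with the connections exchanged, then they are gauge equivalent.

*Proof.* Extend $\nabla$ to $M'$ and set $\hat\nabla=\nabla$ outside $M$. This extension is smooth. Corresponding geodesics coincide outside the interior of $M$, so all points there are matched, with $\psi=\mathrm{Id}$.

By (3.2) applied in $M'$, the map $\psi$ is smooth in the interior of $M'$. So is the map $\hat\psi$ obtained by exchanging the connections. The point $\hat\psi(\psi(p))$ lies on every $\gamma_{p,v}$, so it equals $p$. Likewise $\psi\circ\hat\psi=\mathrm{Id}$.

Hence $\psi$ is a diffeomorphism taking each $\gamma$ onto $\hat\gamma$, and it is the identity outside $M$. Lemma 3.1 finishes the proof. ∎

## 4. Recovery of the jet

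This section proves Theorem 2.1.

### 4.1. Step 1: Normalizing the two connections

Apply Lemma 3.2 to both connections, with the same $\nu$ and the same $x'$. Let $\psi$ identify the flow of $T$ from $\partial M$ with that of $\hat T$. Then $\psi=\mathrm{Id}$ and $d\psi=\mathrm{Id}$ on $\partial M$.

We may therefore assume that both connections satisfy (3.1) in the same coordinates. So does their difference $f=\hat\Gamma-\Gamma$, and we must show that its jet vanishes.

Fix neighborhoods $U\subset\partial M$ of $x_0$ and $\Xi\subset\mathbb R^{n-1}$ of $\xi_0$ on which both convexity conditions hold. Take them so small that the data agree on the rays $(\xi,\varepsilon)$ over $U$ for $\xi\in\Xi$ and small $\varepsilon>0$. Extend both connections smoothly past $\partial M$.

### 4.2. Step 2: The second fundamental forms agree

Put the origin at any point of $U$. Set $d_\alpha=1$, $d_n=2$ and $d^i_{jk}=d_j+d_k-d_i\ge0$. The pullback of $\nabla$ under $(x',x^n)\mapsto(\varepsilon x',\varepsilon^2x^n)$ has the symbols
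$$(\Gamma_\varepsilon)^i_{jk}(x)=\varepsilon^{d^i_{jk}}\,\Gamma^i_{jk}(\varepsilon x',\varepsilon^2x^n).$$
They are smooth in $\varepsilon$. At $\varepsilon=0$, only the constants $\mathrm{II}_{\alpha\beta}=\Gamma^n_{\alpha\beta}(0)$ remain.

Let $\gamma_\varepsilon$ and $\hat\gamma_\varepsilon$ be the affinely parameterized geodesics of $\Gamma_\varepsilon$ and $\hat\Gamma_\varepsilon$ issued from $0$ with velocity $(\xi,1)$, where $\xi\in\Xi$. For small $\varepsilon>0$ they have the same exit ray. The limit of $\gamma_\varepsilon$ is
$$\gamma_0(s)=(s\xi,\zeta(s)),\qquad\zeta(s)=s-\tfrac12\mathrm{II}(\xi,\xi)s^2.$$
It exits transversally at $s=\ell:=2/\mathrm{II}(\xi,\xi)$, and $\zeta>0$ on $(0,\ell)$.

The same description holds for $\hat\gamma_0$. The exit points agree, so $\widehat{\mathrm{II}}(\xi,\xi)=\mathrm{II}(\xi,\xi)$ on $\Xi$. Thus $f^n_{\alpha\beta}=0$ on $U$.

### 4.3. Step 3: Induction on the weight

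Give $\partial_n^mf^i_{jk}|_U$ the weight $2m+d^i_{jk}$. By Step 2, the coefficients of weight zero vanish. Assume that all those of weight less than $k_0\ge1$ vanish on $U$. Then
$$\hat\Gamma_\varepsilon-\Gamma_\varepsilon=\varepsilon^{k_0}h+O(\varepsilon^{k_0+1}),$$
where $h$ is the sum of the Taylor terms in $x^n$ of weight $k_0$, with coefficients frozen at the origin.

It follows that $\hat\gamma_\varepsilon-\gamma_\varepsilon=\varepsilon^{k_0}J+O(\varepsilon^{k_0+1})$ in $C^1$. Here $J=(J',J^n)$ has zero initial data and solves
$$\ddot J^\alpha=-h^\alpha(\dot\gamma_0,\dot\gamma_0),\qquad\ddot J^n+2\,\mathrm{II}(\xi,\dot J')=-h^n(\dot\gamma_0,\dot\gamma_0).$$
By transversality, the exit parameters differ by $a\varepsilon^{k_0}+O(\varepsilon^{k_0+1})$ for some $a$. Equality of the exit rays gives, for some $c$,
$$J(\ell)+a\dot\gamma_0(\ell)=0,\qquad\dot J(\ell)+a\ddot\gamma_0(\ell)=c\,\dot\gamma_0(\ell).$$
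Since $\ddot\gamma_0$ has no tangential part, we conclude:

(i) $J'(\ell)$ and $\dot J'(\ell)$ are parallel to $\xi$;

(ii) if $J'\equiv0$, then $a=c=0$, and hence $J^n(\ell)=\dot J^n(\ell)=0$.

Suppose that $k_0=2m$. By (3.1), the only components of $h$ are
$$h^\beta_{\alpha n}=(x^n)^{m-1}B^\beta_\alpha,\qquad h^n_{\alpha\beta}=(x^n)^mA_{\alpha\beta},$$
and $\operatorname{tr}B=0$. We get $\dot J'=-\frac2m\zeta^mB\xi$. By (i), $B\xi$ is parallel to $\xi$ on $\Xi$. Lemma 3.1 and the trace condition give $B=0$. Now $\ddot J^n=-\zeta^mA(\xi,\xi)$, and (ii) gives $A=0$.

Suppose that $k_0=2m+1$. The only components are now
$$h^\gamma_{\alpha\beta}=(x^n)^mC^\gamma_{\alpha\beta},\qquad h^n_{\alpha n}=(x^n)^mb_\alpha,$$
and $C^\alpha_{\alpha\beta}=0$. We get $\ddot J'=-\zeta^mC(\xi,\xi)$. By (i) and Lemma 3.1, $C^\gamma_{\alpha\beta}=\delta^\gamma_\alpha c_\beta+\delta^\gamma_\beta c_\alpha$. Its trace is $nc_\beta$, so $C=0$. Then $\dot J^n=-\frac2{m+1}\zeta^{m+1}b_\alpha\xi^\alpha$, and (ii) gives $b=0$.

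The origin was an arbitrary point of $U$, so the induction is complete.

For the global statement, note that $\psi$ is defined on a whole collar. After shrinking the collar, $\psi$ extends to a diffeomorphism of $M$, by the uniqueness of collars. Choose $\upsilon$ to make $(\psi^*\hat\nabla)^\upsilon-\nabla$ trace free. This tensor is unaffected by projective changes of either connection, so it vanishes to infinite order on $\partial M$. ∎

## 5. Rigidity for analytic connections

*Proof of Theorem 2.2.* With $\nu$ analytic, the normalization of Section 4.1 is analytic. Then $f$ is analytic and has zero jet, which proves (a).

For (b), let $\Omega$ be the interior of the set of matched points. Take $x_0\in\partial M$ and the local map $\psi$ from (a). The exit times are continuous, so for $p$ close to $x_0$, every geodesic $\gamma$ through $p$ reaches $\partial M$ in one of its two directions within the domain of $\psi$. The image of that arc under $\psi$ is part of $\hat\gamma$. Hence $p$ is matched, and $\Omega\ne\emptyset$.

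Let $p_0$ be an interior point in the closure of $\Omega$. It is matched, and (3.2) provides an analytic map $y$ near it. Fix a direction $v_0$. For $(p,v)$ in a connected product neighborhood of $(p_0,v_0)$, the curve $\hat\gamma_{p,v}$ is a graph near $\psi(p_0)$, depending analytically on $(p,v)$.

The condition $y(p)\in\hat\gamma_{p,v}$ is therefore a system of analytic equations. It holds when $p\in\Omega$, hence on the whole neighborhood. Covering the sphere of directions by finitely many such neighborhoods, we get $p_0\in\Omega$.

Thus every interior point is matched, and the same holds with the connections exchanged. This property is gauge invariant, so Theorem 2.1 and Lemma 3.3 apply. ∎

## 6. Rigidity for simple surfaces

In Steps 1–3, $\nabla$ is any simple connection on a surface $M$. We fix a slightly larger simple $M'$ and any global coordinate $z=x^1+ix^2$ on it.

### 6.1. Step 1: Normalizing an attenuation

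Write $v=(\cos\theta,\sin\theta)$, $v^\perp=(-\sin\theta,\cos\theta)$, $\partial=\partial_z$, and
$$V=\partial_\theta,\qquad X=v\cdot\partial_x=e^{i\theta}\partial+e^{-i\theta}\bar\partial,\qquad X_\perp=v^\perp\cdot\partial_x.$$
The geodesics, parameterized by Euclidean length, are the orbits of the flow $\Phi_t$ of
$$F=X+\lambda V,\qquad\lambda=-\Gamma(v,v)\cdot v^\perp.$$
In this section a prime on a function denotes $\partial_\theta$. The divergence of $F$ with respect to $dx\,d\theta$ is $\lambda'$. A *first integral* is a smooth solution of $Fu=0$.

Expand $u=\sum u_k(x)e^{ik\theta}$, and call $u$ even or odd according to the parity of its modes. The function $\lambda$ has only the modes $\pm1,\pm3$, so $F$ exchanges parity.

Let $\mathcal H_0$ consist of the smooth even functions on $SM$ with modes $k\ge0$. Its elements extend holomorphically to the unit disc in $\mu=e^{2i\theta}$. Let $\mathcal H_{-1}$ consist of the smooth odd functions with modes $k\ge-1$. Since $V$ kills the zero mode,
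$$F\mathcal H_0\subset\mathcal H_{-1},\qquad\mathcal H_0\cdot\mathcal H_{-1}\subset\mathcal H_{-1}.\tag{6.1}$$
A real element of $\mathcal H_{-1}$ is a one-form $a=a^1\cos\theta+a^2\sin\theta$. We set $\star da=\partial_1a^2-\partial_2a^1$.

For a real even $U$, let $\tilde U$ be the real function with zero mean in $\theta$ such that $U+i\tilde U\in\mathcal H_0$. If $U$ is also a first integral, then $\beta(U):=F\tilde U$ is a real one-form by (6.1). Its mode $-1$ is $-i\bar\partial U_0+4\lambda_{-3}U_2$. Hence
$$-\star d\beta(U)=\mathcal DU:=\Delta U_0-16\operatorname{Im}\partial(\lambda_{-3}U_2).\tag{6.2}$$

**Lemma 6.1.** There is a real even first integral $U$ with $\mathcal DU>0$ on $M$.

*Proof.* Let $\rho(x,\theta)\in(0,\pi)$ be the angle at which the geodesic through $(x,\theta)$ enters $M'$. It is a first integral on $SM$. By transversality at $\partial M'$, its differential never vanishes.

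Put $\rho^*(x)=\max_\theta\rho$. Where $\rho=\rho^*$, we have $V\rho=0$, and so $\partial_x\rho\ne0$. By compactness, there are $c,\delta>0$ with $|\partial_x\rho|^2\ge c$ wherever $\rho\ge\rho^*-\delta$. Since $\rho$ is Lipschitz, the set $\{\rho\ge\rho^*-\delta/2\}$ has length at least some $c_1>0$ in every fiber.

Let $U$ be the even part of $e^{s\rho}$. For large $s$, (6.2) gives
$$2\pi\mathcal DU\ge\int\big(s^2|\partial_x\rho|^2-Cs\big)e^{s\rho}\,d\theta\ge c_1(cs^2-Cs)e^{s(\rho^*-\delta/2)}-2\pi Cs\,e^{s(\rho^*-\delta)}>0.\qquad∎$$

The reduction to an imaginary attenuation in the next lemma is a scalar version of the factorization used in [14].

**Lemma 6.2.** Every $b\in\mathcal H_{-1}$ can be written as $b=Fw+ia$, where $w\in\mathcal H_0$ and $a$ is a real one-form with $\star da>0$.

*Proof.* Solve $F\rho=\operatorname{Re}b$ with $\rho$ real and smooth, by integrating an extension of $\operatorname{Re}b$ along the orbits in $M'$. Taking the even part, we may assume $\rho$ even.

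With $w=\rho+i\tilde\rho$, the function $b-Fw\in\mathcal H_{-1}$ is imaginary. It therefore equals $ia$ for a real one-form $a$. Adding $s(U+i\tilde U)$ to $w$, with $U$ from Lemma 6.1, adds $s\mathcal DU$ to $\star da$. Take $s$ large. ∎

### 6.2. Step 2: Holomorphicity propagates from the boundary

The next estimate combines the Pestov identities of [5, 1] and [15]. Norms and inner products refer to $dx\,d\theta$.

**Lemma 6.3.** Let $D=F+ia$ with $a$ a real one-form. If $f\in C^\infty(SM)$ vanishes over $\partial M$, then
$$\|VDf\|^2-\|Df\|^2\ge-2\pi\sum_kk\int_M\star da\,|f_k|^2\,dx.$$

*Proof.* Set $K=[V,D]=X_\perp+\lambda'V+ia'$ and $\kappa=F\lambda'-X_\perp\lambda+\lambda^2$. Direct computation gives
$$[V,K]=-D+(\lambda+\lambda'')V,\qquad[D,K]=-\lambda'K-\lambda D+\kappa V+i\star da.\tag{6.3}$$
The formal adjoints are $D^*=-D-\lambda'$ and $K^*=-K-\lambda''$. Since $Vf$ vanishes over $\partial M$, integration by parts yields
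$$(DVf,Kf)=-(Vf,KDf)+(\lambda Vf,Df)-(\kappa Vf,Vf)-(Vf,i\star da\,f),$$
$$-(Vf,KDf)=-(Kf,VDf)+\|Df\|^2-(\lambda Vf,Df).$$
Combine these, take real parts and use $K=VD-DV$:
$$\|VDf\|^2-\|Df\|^2=\|DVf\|^2-(\kappa Vf,Vf)-2\pi\sum_kk\int_M\star da\,|f_k|^2\,dx.$$

It remains to show that the first two terms on the right have a nonnegative sum. Transport the vector $V$ by the flow from the point where an orbit enters $M'$, and write the result as
$$y_0F+y_1(X_\perp+\lambda'V)+y_2V.$$
By (6.3) with $a=0$, we have $\dot y_1=\lambda'y_1+y_2$ and $\dot y_2=-\kappa y_1$. Here $y_1$ is the normal component of a Jacobi field vanishing on $\partial M'$. By simplicity, it has no zeros over $M$.

Thus $r=y_2/y_1$ is smooth on $SM$ and satisfies $Fr+\lambda'r+r^2+\kappa=0$. One more integration by parts gives
$$\|DVf\|^2-(\kappa Vf,Vf)=\|DVf-rVf\|^2\ge0.\qquad∎$$

**Proposition 6.4.** Let $b\in\mathcal H_{-1}$. Let $u\in C^\infty(SM)$ be even and vanish over $\partial M$. If $(F+b)u\in\mathcal H_{-1}$, then $u\in\mathcal H_0$.

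*Proof.* Take $w$ and $a$ from Lemma 6.2, and put $D=F+ia$. Then $D(e^wu)=e^w(F+b)u\in\mathcal H_{-1}$.

Let $f$ be the sum of the negative modes of $e^wu$. It vanishes over $\partial M$, and $Df\in\mathcal H_{-1}$ by (6.1). Since $f$ has modes $k\le-2$, the function $Df$ has modes $k\le1$. So $Df$ has only the modes $\pm1$, and $\|VDf\|=\|Df\|$.

Lemma 6.3 and $\star da>0$ force $f=0$. Hence $e^wu\in\mathcal H_0$, and then $u\in\mathcal H_0$. ∎

### 6.3. Step 3: Holomorphic integrating factors

**Proposition 6.5.** For every $b\in\mathcal H_{-1}$ there is $w\in\mathcal H_0$ with $Fw=b$.

*Proof.* By Lemma 6.2, we may assume $b=ia$ with $a$ a real one-form. Suppose that a real even first integral $U$ satisfies $\mathcal DU=-\star da$. As $M$ is a disc, $a=\beta(U)+d\phi$ for some real $\phi$, and $w=U+i\tilde U+i\phi$ is a solution.

It therefore suffices to show that $\mathcal D$ maps the real even first integrals onto $C^\infty(M;\mathbb R)$. We use the duality argument of [17].

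*An elliptic operator.* Choose a positive even solution $m$ of $(F+\lambda')m=0$ on $SM'$, by integrating along the orbits in a still larger disc and taking the even part. For $f$ compactly supported over the interior of $M'$, set
$$If=\int f\circ\Phi_t\,dt,$$
the integral over the whole orbit. This is a first integral. The measure $m\,dx\,d\theta$ is invariant, so it induces a positive measure $\sigma$ on the space of orbits. For every first integral $U$,
$$\int Uf\,dx\,d\theta=\int U\,I(f/m)\,d\sigma.\tag{6.4}$$

For real $\chi\in C_0^\infty(\operatorname{int}M')$, put
$$f_\chi=\Delta\chi+16\operatorname{Im}\big(\lambda_{-3}\,\partial\chi\,e^{-2i\theta}\big).$$
Then $2\pi\int\chi\,\mathcal DU\,dx=\int Uf_\chi\,dx\,d\theta$. Define $N\chi=\mathcal DI(f_\chi/m)$. By (6.4), $N$ is symmetric and
$$2\pi(N\chi,\chi)=\int|I(f_\chi/m)|^2\,d\sigma.\tag{6.5}$$

We use the following fact; see [9, Section 4] and [6, Appendix B]. For a simple family of curves and smooth weights $\alpha_1,\alpha_2$, the operator $\chi\mapsto\int\alpha_1I(\alpha_2\chi)\,d\theta$ is pseudodifferential of order $-1$ in the interior. Its principal symbol is $2\pi\int\alpha_1\alpha_2\,\delta(v\cdot\xi)\,d\theta$.

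It follows that $N=\Delta N_0\Delta$ modulo operators of order two, where $N_0$ has order $-1$ and a positive principal symbol. So $N$ is elliptic.

Compose $N$ on the right with a properly supported parametrix and a Seeley extension operator from $M$, and restrict to $M$. The result is the identity plus a bounded map $L^2(M)\to C^\infty(M)$. By the Fredholm alternative, the range of $\chi\mapsto(N\chi)|_M$ is cut out of $C^\infty(M;\mathbb R)$ by finitely many $L^2(M)$ orthogonality conditions.

*The cokernel is trivial.* Let a real $\chi\in L^2(M)$, extended by zero, be orthogonal to that range. Then $N\chi=0$ in $\operatorname{int}M'$, so $\chi$ is smooth there. By (6.5), $I(f_\chi/m)=0$. By (6.4), $\int\chi\,\mathcal DU\,dx=0$ for every real even first integral $U$ over $\operatorname{int}M'$.

Set
$$G=(F+\lambda')X_\perp\chi=XX_\perp\chi+V(\lambda X_\perp\chi).$$
This function is real and even, with zero mean in $\theta$. By (6.2) and integration by parts,
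$$0=\pi\int\chi\,\mathcal DU\,dx=-\int X_\perp\chi\,F\tilde U\,dx\,d\theta=\int G\tilde U\,dx\,d\theta=-\int\tilde GU\,dx\,d\theta.$$
Taking $U=I(\tilde G/m)$ and using (6.4), we get $I(\tilde G/m)=0$. Consequently
$$q=m\int_{t<0}(\tilde G/m)\circ\Phi_t\,dt$$
is smooth, real and odd, vanishes over $\partial M$, and solves $(F+\lambda')q=\tilde G$.

Now put $u=e^{-3i\theta}(X_\perp\chi+iq)$. It is even, vanishes over $\partial M$, and satisfies
$$(F+\lambda'+3i\lambda)u=e^{-3i\theta}(G+i\tilde G).$$
The right side is in $\mathcal H_{-1}$, because $G+i\tilde G$ has modes $k\ge2$. Also $\lambda'+3i\lambda\in\mathcal H_{-1}$, because its mode $-3$ cancels.

By Proposition 6.4, $u\in\mathcal H_0$, so $X_\perp\chi+iq$ has modes $k\ge3$. Its real part $X_\perp\chi$ then has no modes $\pm1$. Hence $d\chi=0$, and $\chi=0$. ∎

### 6.4. Step 4: Every point is matched

*Proof of Theorem 2.3.* By Theorem 2.1, we may assume that $\hat\nabla-\nabla$ vanishes to infinite order on $\partial M$. Extend both connections to a slightly larger disc $M_1$, simple for both, with $\hat\nabla=\nabla$ outside $M$.

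Since $\hat{\mathcal S}=\mathcal S$, each first integral $u$ of $F$ on $SM_1$ determines a function $\hat u$ that is constant on the orbits of $\hat F$ and equals $u$ outside the interior of $M$. This function is smooth. Indeed, near any point over $M$, it is $u\circ\hat\Phi_{t}$ for a fixed $t$ that carries the point outside $M$. If $u$ is even, so is $\hat u$.

Fix an interior point $p$ of $M$. Use the global coordinate $z=\exp_p^{-1}$ of $\nabla$ for both connections. The $\nabla$-geodesics through $p$ are now straight lines, and their lifts form the zero set of
$$\eta=\operatorname{Im}(e^{-i\theta}z).$$
Thus $\lambda=0$ where $\eta=0$. Since $X_\perp\eta=1$, the quotient $\lambda/\eta$ is smooth. For $z\ne0$, it is a cubic form in $v$ divided by one of its linear factors. By continuity, it has only the modes $0,\pm2$ everywhere.

Set
$$P=z-e^{2i\theta}\bar z=2ie^{i\theta}\eta\in\mathcal H_0,\qquad b=e^{i\theta}\bar z\,\lambda/\eta\in\mathcal H_{-1}.$$
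We have $XP=0$ and $VP=-2ie^{2i\theta}\bar z$, so $FP=-bP$. By Proposition 6.5 on $M_1$, there is $w\in\mathcal H_0$ with $Fw=b$. Then
$$W=e^wP\in\mathcal H_0$$
is a first integral vanishing exactly on the geodesics through $p$.

The phase
$$Q=-\mu e^{2i\operatorname{Im}w}$$
equals $W/\overline W$ on the dense set $\eta\ne0$. It is therefore a smooth even first integral. It has modulus one, and winding number one in $\mu$ on every fiber.

Transfer $W$ and $Q$ to first integrals $\hat W$ and $\hat Q$ of $\hat F$. They satisfy $|\hat Q|=1$ and $\hat W=\hat Q\,\overline{\hat W}$. The winding number of $\hat Q$ is constant, so it equals its exterior value, one.

Let $f$ be the sum of the negative modes of $\hat W$. It vanishes over $\partial M$, and $\hat Ff=-\hat F(\hat W-f)\in\mathcal H_{-1}$. Proposition 6.4 for $\hat\nabla$, with zero attenuation, gives $f=0$. Thus $\hat W\in\mathcal H_0$.

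On $\partial M$, the zero mode $\hat W_0$ equals $W_0=e^{w_0}z$, which has nonzero degree. Hence $\hat W_0(y)=0$ at some interior point $y$ of $M$. We claim that $\hat W$ vanishes on the whole fiber over $y$.

On that fiber, write $\hat Q=\mu e^{2i\phi}$ with $\phi$ real and smooth. Choose $h$ holomorphic in the unit disc and smooth up to the circle, with $\operatorname{Im}h=\phi$ there. The holomorphic function $H=e^{-h}\hat W(y,\cdot)$ satisfies
$$H=\mu\overline H\quad\text{on }|\mu|=1.$$
Comparing Fourier coefficients gives $H=H(0)+\overline{H(0)}\,\mu$. But $H(0)=e^{-h(0)}\hat W_0(y)=0$, which proves the claim.

So every $\hat\nabla$-geodesic through $y$ corresponds to a $\nabla$-geodesic through $p$. This defines a continuous injection from the circle $S_yM$ to the circle $S_pM$, and such a map is onto. Therefore $p$ is matched.

The same argument applies with the connections exchanged, and Lemma 3.3 completes the proof. ∎

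### 6.5. Thermostats

*Proof of Corollary 2.4.* By Theorem 2.3, we may assume that the two Weyl connections are projectively equivalent. The metrics are still conformal on $\partial M$, because $d\psi=\mathrm{Id}$ there. We compare them through their complex null directions, as in [13].

In a global isothermal coordinate for $g$, one null line of $\hat g$ is spanned by $L=\bar\partial+k\partial$, where $|k|<1$ and $k=0$ on $\partial M$. A Weyl connection preserves the null lines of its metric. Hence $\hat\nabla_LL$ is parallel to $L$, and by projective equivalence so is $\nabla_LL$.

Since $\nabla$ preserves the lines spanned by $\partial$ and $\bar\partial$, this means that $Lk=ck$ for a smooth function $c$. The field $L$ is a Cauchy–Riemann operator for $\hat g$ on the disc $M$, so we can solve $Lh=c$ smoothly. Then $ke^{-h}$ is holomorphic for $\hat g$ and vanishes on $\partial M$. Thus $k=0$, and $\hat g=e^{2\varphi}g$.

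Replace $(\hat g,\hat\omega)$ by $(g,\hat\omega+d\varphi)$. By (2.1) and projective equivalence, the vector $(\hat\omega+d\varphi-\omega)^\sharp$ is parallel to every vector. It is therefore zero. ∎
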